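# Consistency of Kac's model and contraction of the Boltzmann flow without moment conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kac's process of $N$ hard spheres in $\mathbb R^3$ is shown to follow the spatially homogeneous Boltzmann equation to within $CN^{-1/3}$ in expected Wasserstein-1 distance, at all times and from every initial state of unit energy. The rate is optimal and the constant is absolute. The proof rests on a counterpart for hard spheres of Tanaka's theorem: on measures of given momentum and energy, the Boltzmann flow is globally Lipschitz in the Wasserstein-1 distance, with an exponentially decaying constant. For general kernels of hard-sphere type in dimension $d\ge3$, we obtain Lipschitz stability and an algebraic rate in a weighted distance, again with no moment condition.

## 1. Kac process and Boltzmann flow

In Kac's model [8] of a spatially homogeneous gas, $N$ velocities in $\mathbb R^d$ change by random elastic collisions. Norris [14] proved that the empirical distribution is insensitive to the choice of $N$, provided the initial state has a bounded moment of order $p>2$. He left open the case $p=2$, where only the conserved quantities are controlled, and pointed to the lack of a quantitative stability estimate for the Boltzmann equation in that case. We treat both questions.

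Fix $d\ge3$. Two particles with velocities $v,v_*$, separating in direction $\sigma\in S^{d-1}$, acquire the velocities
$$
v'=\tfrac12(v+v_*)+\tfrac12|v-v_*|\sigma,\qquad v_*'=v+v_*-v'.
$$
Set $u=(v-v_*)/|v-v_*|$. We consider kernels $B(v-v_*,d\sigma)=|v-v_*|\,b(u\cdot\sigma)\,d\sigma$, where $d\sigma$ is the uniform distribution and $B(u,\cdot)$ is a probability measure. We assume that, for some $\kappa<\infty$,
$$
\|B(v,\cdot)-B(w,\cdot)\|_{\rm TV}\le\kappa|v-w|.\tag{1.1}
$$
This is the class studied in [14]. Replacing $b$ by its even part does not change the dynamics, so we take $b$ even. By *hard spheres* we mean the case $d=3$, $b=1$.

The Boltzmann sphere $\mathcal S$ consists of the probability measures with $\langle v,\mu\rangle=0$ and $\langle|v|^2,\mu\rangle=1$. Write $\gamma$ for its Maxwellian element and $\mathcal S_N$ for its $N$-point empirical measures. A Kac process $(\mu^N_t)_{t\ge0}$ is the Markov chain in $\mathcal S_N$ in which each unordered pair collides at rate $B(v-v_*,d\sigma)/N$. Our clock runs at half the speed of that in [14]. Initial states are nonrandom until Section 8. Define
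$$
Df(v,v_*)=\int\{f(v')+f(v_*')-f(v)-f(v_*)\}B(v-v_*,d\sigma)
$$
and $\langle f,Q(\mu)\rangle=\frac12\iint Df\,d\mu\,d\mu$. The Boltzmann equation is
$$
\mu_t=\mu_0+\int_0^tQ(\mu_s)\,ds.\tag{1.2}
$$
By [9], it has a unique solution $(\phi_t\mu)_{t\ge0}$ in $\mathcal S$ starting from any $\mu\in\mathcal S$. This solution is continuous for the norm $\|\zeta\|_{\rm TV,2}=\langle1+|v|^2,|\zeta|\rangle$. By [9] and [14, Proposition 3.1], for all $p\ge2$ and all initial states,
$$
\langle|v|^p,\phi_t\mu\rangle+\mathbb E\langle|v|^p,\mu^N_t\rangle\le C(B,p)(1+t^{2-p}).\tag{1.3}
$$

Write $W_1$ for the Wasserstein-1 distance.

**Theorem 1.1.** *For hard spheres, there are absolute constants $C<\infty$ and $\lambda>0$ such that, for every $N\ge2$, every Kac process in $\mathcal S_N$, every $\mu\in\mathcal S$ and all $t\ge0$,*
$$
\mathbb E\sup_{t\le s\le t+1}W_1(\mu^N_s,\phi_s\mu)\le C\big(e^{-\lambda t}W_1(\mu_0^N,\mu)+N^{-1/3}\big).
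$$

The rate is optimal, since every $N$-point measure lies at distance at least $cN^{-1/3}$ from $\gamma$. By the triangle inequality, any two hard-sphere processes with $N\le N'$, however coupled, satisfy
$$
\mathbb E\sup_{t\le s\le t+1}W_1(\mu^N_s,\mu_s^{N'})\le C\big(e^{-\lambda t}W_1(\mu_0^N,\mu_0^{N'})+N^{-1/3}\big).
$$
Behind these estimates is the following property of the limit equation.

**Theorem 1.2.** *For hard spheres, there are absolute constants $C<\infty$ and $\lambda>0$ such that, for all $\mu,\nu\in\mathcal S$ and all $t\ge0$,*
$$
W_1(\phi_t\mu,\phi_t\nu)\le Ce^{-\lambda t}\,W_1(\mu,\nu).
$$

For other kernels we use a weight. Set $\langle v\rangle=1+|v|$. For $p\ge1$, let $\mathcal F_p$ be the set of locally Lipschitz functions with $f(0)=0$ and $|\nabla f|\le\langle v\rangle^{p-1}$. Set
$$
\|\zeta\|_{(p)}=\sup_{f\in\mathcal F_p}\langle f,\zeta\rangle,\qquad W^{(k)}(\mu,\nu)=\|\mu-\nu\|_{(k)}.
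$$
Then $W^{(1)}=W_1$. The distance $W$ of [14] uses test functions $(1+|v|^2)\hat f$ with $|\hat f|\le1$ and $|\nabla\hat f|\le1$. For $1\le k<2$ we have $W_1\le W^{(k)}\le CW$.

**Theorem 1.3.** *Let $d\ge3$ and let $B$ satisfy (1.1). There is a $k_0(B)\in[1,2)$ with the following property. Let $k\in[k_0,2)$, let $\alpha\in(0,1/d]$ with $\alpha<1-k/2$, and let $T<\infty$. Then there is a constant $C(B,k,\alpha,T)$ such that, for all $\mu,\nu\in\mathcal S$ and all Kac processes,*
$$
\sup_{t\le T}W^{(k)}(\phi_t\mu,\phi_t\nu)\le CW^{(k)}(\mu,\nu),\tag{1.4}
$$
$$
\mathbb E\sup_{t\le T}W^{(k)}(\mu_t^N,\phi_t\mu)\le C\big(W^{(k)}(\mu_0^N,\mu)+N^{-\alpha}\big).\tag{1.5}
$$
*If $b$ is bounded and bounded away from $0$, then Theorems 1.1 and 1.2 hold for $B$, with $W^{(k)}$ in place of $W_1$, with $N^{-\alpha}$ in place of $N^{-1/3}$, and with constants depending on $B,k,\alpha$.*

The change of distance from [14] is necessary: the estimate of [14, Theorem 1.1] is false for $p=2$. To see this, start two independent hard-sphere processes with two particles at $\pm\sqrt{N/2}\,e_1$ and all others at rest. With probability bounded below in $N$, at time $N^{-1/2}$ the first process has had no collision and the second has had exactly one, in which a fast particle hit one at rest and each left with at most two thirds of its energy. For large $N$, the function $\hat f=(1-||v|-\sqrt{N/2}|)^+$ then shows that the two states are at $W$-distance at least $1/2$.

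The obstacle at $p=2$ is that Gronwall estimates involve $\exp(C\int_0^t\langle|v|^3,\mu_s\rangle ds)$, and (1.3) just fails to make the integral finite. We avoid third moments as follows. A fast particle sees the gas as almost at rest, and passes its energy down a cascade which forgets everything except the conserved quantities. So a test function transported by the linearized equation becomes a multiple of $|v|^2$ plus a term of lower order, and differences of elements of $\mathcal S$ do not see $|v|^2$.

Section 2 sets up the linearized equation. Section 3 analyses it in a gas at rest, and Section 4 gives a gradient estimate in an arbitrary gas. The two are combined in Section 5. The martingale of the Kac process is estimated in Section 6, and the theorems are proved in Section 7. Section 8 deduces propagation of chaos and describes earlier work.

## 2. Linearized equation and comparison formula

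Fix $k\in[1,2)$. Constants $c,C$ may depend on $B$ and $k$. Write $\mathbb B_R=\{|v|\le R\}$. Fix a smooth function $\chi$ with $1_{\mathbb B_1}\le\chi\le1_{\mathbb B_2}$.

Suppose that $f=a|v|^2+g$ with $a\in\mathbb R$ and $g=O(\langle v\rangle^k)$. This decomposition is unique. Set
$$
\|f\|=\sup_v\frac{|g(v)|}{\langle v\rangle^k},\qquad[f]=\operatorname*{ess\,sup}_v\frac{|\nabla g(v)|}{\langle v\rangle^{k-1}}.
$$
Let $X$ be the space of such functions which are locally Lipschitz, with $f(0)=0$ and $[f]<\infty$. On $X$ we have $\|f\|\le[f]$ and $Df=Dg$, and
$$
|\langle f,\mu-\nu\rangle|\le[f]\,W^{(k)}(\mu,\nu),\qquad\mu,\nu\in\mathcal S.\tag{2.1}
$$

The function $Df$ is symmetric in $(v,v_*)$ and vanishes at $(0,0)$. The velocities $v',v_*'$ are 1-Lipschitz in $v$, so (1.1) gives
$$
|\nabla_vDf(v,v_*)|\le C[f](\langle v\rangle+|v_*|)^k.
$$
Set $\tilde Df(v,v_*)=Df(v,v_*)-Df(v,0)-Df(0,v_*)$. On integrating the gradient bound in the smaller of the two variables, we obtain
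$$
|\tilde Df(v,v_*)|\le C[f](|v|\wedge|v_*|)(\langle v\rangle+|v_*|)^k\le C[f]\langle v\rangle^k\langle v_*\rangle^k.\tag{2.2}
$$
Let $\mathcal P$ be the set of probability measures with $\langle|v|^2,\rho\rangle\le1$. For $\rho\in\mathcal P$, define
$$
L_0f(v)=Df(v,0),\qquad L_\rho f(v)=L_0f(v)+\int\tilde Df(v,v_*)\rho(dv_*).
$$
Up to an additive constant, $L_\rho f$ is $\int Df(\cdot,v_*)\rho(dv_*)$, whenever that integral converges. We have $L_\rho f(0)=0$ and
$$
|L_0f|\le C\|f\|\langle v\rangle^{k+1},\qquad|L_\rho f-L_0f|\le C[f]\langle v\rangle^k,\qquad|\nabla L_\rho f|\le C[f]\langle v\rangle^k.\tag{2.3}
$$

An *environment* is a measurable family $(\rho_t)$ in $\mathcal P$. A *solution* of
$$
\partial_tf_t=L_{\rho_t}f_t\tag{2.4}
$$
is a jointly continuous function, with $f_t\in X$ and $[f_t]$ locally bounded in $t$, which satisfies the integrated equation at every $v$.

For a Kac process, define a signed measure $M_t$ by
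$$
\mu_t^N=\mu_0^N+\int_0^tQ(\mu^N_s)\,ds+M_t.
$$
Then $M_t(A)$ is a martingale for each Borel set $A$. Also $M_t$ is supported in $\mathbb B_{\sqrt N}$, and $\langle|v|^2,M_t\rangle=0$.

**Lemma 2.1.** *Let $(\mu_s)$ solve (1.2) in $\mathcal S$. Let $(\nu_s)$ be a Kac process, or a second solution in $\mathcal S$, in which case set $M=0$. Set $\rho_s=(\mu_s+\nu_s)/2$. Suppose that $(f_{t-s})_{s\le t}$ solves (2.4) in the environment $(\rho_{t-s})_{s\le t}$. Then, for $0<\tau\le\tau'\le t$,*
$$
\langle f_{\tau'},\nu_{\tau'}-\mu_{\tau'}\rangle-\langle f_\tau,\nu_\tau-\mu_\tau\rangle=\langle f_{\tau'},M_{\tau'}-M_\tau\rangle+\int_\tau^{\tau'}\langle L_{\rho_s}f_s,M_s-M_\tau\rangle\,ds.
$$

*Proof.* The measure $\zeta_s=\nu_s-\mu_s-(M_s-M_\tau)$ has time derivative $Q(\nu_s)-Q(\mu_s)$. Since $Df$ is symmetric and $\nu_s-\mu_s$ has mass zero,
$$
\langle f,Q(\nu_s)-Q(\mu_s)\rangle=\langle L_{\rho_s}f,\nu_s-\mu_s\rangle.
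$$
All moments are bounded on $[\tau,t]$, so Fubini's theorem justifies the product rule. This gives $\frac d{ds}\langle f_s,\zeta_s\rangle=\langle L_{\rho_s}f_s,M_s-M_\tau\rangle$, which we integrate. ∎

The identity holds path by path, so it does not matter that $f_s$ depends on the future of the Kac process.

## 3. Collisions with a gas at rest

Take $v_*=0$ and set $x=\sqrt{(1+u\cdot\sigma)/2}$. Then $|v'|=x|v|$, and the cosine of the angle between $v$ and $v'$ is also $x$. Let $\theta(dx)$ be twice the law of $x$ under $B(u,\cdot)$, and set $\theta_p=\int x^p\theta(dx)$. Then $\theta$ has a density on $(0,1)$, with $\theta_0=2$, $\theta_2=1$ and $\theta_p<1$ for $p>2$.

For a function on $S^{d-1}$, let $A_x$ denote the operator which averages, at $u$, over $\{u':u\cdot u'=x\}$. Define
$$
Kf(ru)=\int\big(A_xf(rx\,\cdot)\big)(u)\,\theta(dx).
$$
If $f(0)=0$, then $L_0f=|v|(Kf-f)$. The operator $|v|(K-I)$ is bounded on $C(\mathbb B_R)$ for each $R$. It therefore generates a positive semigroup $P_t$ on continuous functions, which preserves the condition $f(0)=0$.

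Since $K|v|^p=\theta_p|v|^p$, we have
$$
P_t|v|^2=|v|^2,\qquad P_t|v|\le|v|+t|v|^2,\qquad P_t|v|^p\le C(p)t^{2-p}|v|^2\quad(p\ge2).\tag{3.1}
$$
For the last bound, with $p>2$, Hölder's inequality shows that $y(t)=|v|^{-2}P_t|v|^p$ satisfies $\dot y\le-(1-\theta_p)y^{1+1/(p-2)}$.

Call $k$ *admissible* if there is a constant $C$ such that, for all $t\in(0,1]$, all $R\ge1$ and all continuous $f$ with $f(0)=0$ and $|f|\le\langle v\rangle^k$,
$$
\|P_tf\|\le C,\qquad\text{and}\qquad\|P_tf\|\le Ct^{-k}R^{-1}\ \text{ if $f$ vanishes on }\mathbb B_R.\tag{3.2}
$$
This includes the assertion that $P_tf$ has the form $a|v|^2+O(\langle v\rangle^k)$.

**Proposition 3.1.** *For every $B$, all $k<2$ sufficiently close to $2$ are admissible. For hard spheres, $k=1$ is admissible.*

*Proof.* Set $F=P_tf$. Let $\Lambda=1$ in the first case of (3.2) and $\Lambda=t^{-k}R^{-1}$ in the second. We must show that $\|F\|\le C\Lambda$.

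*Reduction to a stationary equation.* We claim that
$$
|F|\le C\Lambda\ \text{ on }\mathbb B_1,\qquad|F-KF|\le C\Lambda\langle v\rangle^k\ \text{ on }\mathbb R^d.\tag{3.3}
$$
Consider the first case. On $\mathbb B_{1/t}$ the generator has norm at most $3/t$ for the weight $\langle v\rangle^k$, so $|F|\le e^3\langle v\rangle^k$ there. For $|v|\ge1/t$, use the identity $|v|(KF-F)=P_tL_0f$ and the bound $|L_0f|\le C(|v|+|v|^{k+1})$. By (3.1),
$$
|F-KF|\le C(1+t|v|+t^{1-k}|v|)\le C|v|^k.
$$
In the second case, $F$ vanishes on $\mathbb B_R$ and $|L_0f|\le C|v|^{k+2}/R$. So (3.1) gives $|F-KF|\le Ct^{-k}R^{-1}|v|$. This proves (3.3).

Set $F_1=F1_{\{|v|>1\}}$ and $\varphi=F_1-KF_1$. Then $|\varphi|\le C\Lambda|v|^k1_{\{|v|>1\}}$. On any ball, $|F_1|$ is bounded by a multiple of $|v|^3$, and $\theta_3<1$, so $K^nF_1\to0$. Hence
$$
F_1=\sum_{n\ge0}K^n\varphi.
$$
Let $\Pi_\ell$ be the projection onto spherical harmonics of degree $\ell$, acting on each sphere $\{|v|=r\}$. It commutes with $K$, with $P_t$ and with radial cutoffs. We estimate the radial and nonradial parts of the series separately.

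*Radial part.* Let $U$ be the renewal measure for the law of $-\log x$ under the probability measure $x^2\theta(dx)$. This law has a density and a finite exponential moment. Write $m$ for its mean. By Stone's decomposition with exponential remainder [1, Theorem VII.2.10], there is an $\varepsilon>0$ such that, on $[0,\infty)$,
$$
U(dz)=m^{-1}dz+U'(dz),\qquad\int e^{\varepsilon z}|U'|(dz)<\infty.
$$
Set $\hat\varphi(y)=e^{-2y}\Pi_0\varphi(e^y)$, so that $|\hat\varphi(y)|\le C\Lambda e^{-(2-k)y}1_{\{y>0\}}$. If $2-k\le\varepsilon$, then for $y>0$,
$$
e^{-2y}\Pi_0F_1(e^y)=\int_{[0,y]}\hat\varphi(y-z)U(dz)=\frac1m\int_0^\infty\hat\varphi(z)\,dz+O(\Lambda e^{-(2-k)y}).
$$
The constant term is $O(\Lambda)$. It follows that $\|\Pi_0F\|\le C\Lambda$.

*Nonradial part.* Set $\Pi=I-\Pi_0$ and
$$
c_n(k)=\int\|A_{x_1}\cdots A_{x_n}\Pi\|_{\rm op}\prod_{i=1}^nx_i^k\,\theta(dx_i),
$$
where the operator norm is taken on $C(S^{d-1})$. Then $|K^n\Pi\varphi|\le C\Lambda c_n(k)|v|^k$. The sequence $c_n(k)$ is submultiplicative, so it is summable as soon as one term is less than $1$.

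By the Funk–Hecke formula, $A_x\Pi_\ell=G_\ell(x)\Pi_\ell$, where $G_\ell$ is the Gegenbauer polynomial normalized by $G_\ell(1)=1$. Also $\|\Pi_\ell\|_{\rm op}\le n_\ell$, where $n_\ell=O(\ell^{d-2})$ is the dimension of the range. Thus
$$
\|A_{x_1}\cdots A_{x_n}\Pi\|_{\rm op}\le2\wedge\sum_{\ell\ge1}n_\ell\prod_{i=1}^n|G_\ell(x_i)|.\tag{3.4}
$$
We have $|G_\ell|\le1$. Since $d\ge3$, on any compact subset of $(0,1)$ we also have $|G_\ell|\le(1-c)\wedge C\ell^{-1/2}$ for all $\ell\ge1$. So, if the $x_i$ are independent with law $x^2\theta(dx)$, the right side of (3.4) tends to $0$ almost surely. Hence $c_n(2)<1$ for some $n$, and by continuity $c_n(k)<1$ for $k$ close to $2$. This proves the first assertion.

*Hard spheres.* Now $\theta(dx)=4x\,dx$ and $k=1$. The law of $-\log x$ under $x^2\theta(dx)$ is exponential, so $U=\delta_0+4\,dz$. The radial argument therefore applies.

Next take $\Pi=I-\Pi_0-\Pi_1$ in the definition of $c_n$. The $G_\ell$ are the Legendre polynomials and $n_\ell=2\ell+1$. By Cauchy–Schwarz,
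$$
\int_0^14x^2|G_\ell(x)|\,dx\le\frac4{\sqrt{5(2\ell+1)}}\le\frac45,\qquad\ell\ge2.
$$
Hence
$$
c_n(1)\le\sum_{\ell\ge2}(2\ell+1)\Big(\frac{16}{5(2\ell+1)}\Big)^{n/2}\to0.
$$
This deals with the harmonics of degree at least $2$.

The harmonics of degree $1$ are critical, because momentum is conserved, and for them we return to the evolution equation. Write $\Pi_1f(ru)=H(r)\cdot u$, so that $|H|\le3(1+r)$. Then $P_t$ acts on $H$ by the positive semigroup $P'_t$ with generator
$$
L'H(r)=r\Big(\int_0^14x^2H(rx)\,dx-H(r)\Big).
$$
We have $L'r=0$, $L'1=r/3$ and $L'r^2=-r^3/5$. The first two identities give $P'_t(1+r)=1+r+tr/3$, which settles the first case of (3.2). The third, together with $(P_t'r^2)^2\le rP_t'r^3$, gives $P_t'r^2\le5r/t$. This settles the second case, in which $|H|\le6r^2/R$. ∎

## 4. Gradient estimate for the linearized equation

The perturbation $L_\rho-L_0$ in (2.3) costs a derivative. We now recover that derivative. In order to construct solutions later, we allow a truncation. For $n\in\mathbb N$, set
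$$
L^n_\rho f(v)=L_0f(v)+\chi(v/n)\int_{\mathbb B_n}\tilde Df(v,v_*)\rho(dv_*),
$$
and set $L^\infty_\rho=L_\rho$. The first two bounds in (2.3) hold uniformly in $n$. If $n<\infty$ and $R\ge3n$, the values of $L^n_\rho f$ on $\mathbb B_R$ depend only on those of $f$ on $\mathbb B_R$.

**Proposition 4.1.** *There are constants $c,\eta_0>0$ and $\beta,C<\infty$ with the following property. Let $n\le\infty$, and let $\partial_tf_t=L^n_{\rho_t}f_t$ on $[0,T]$, with $f_0\in X$ and $\|f_t\|$ bounded. If $n=\infty$, assume that $[f_t]$ is bounded. If $n<\infty$, assume only that $f_t$ is Lipschitz on each ball, uniformly in $t$. Then*
$$
\sup_{t\le T}e^{-\beta t}[f_t]\le C\Big([f_0]+\sup_{t\le T}e^{-\beta t}\|f_t\|\Big).\tag{4.1}
$$
*If $n=\infty$ and $W_1(\rho_t,\gamma)\le\eta_0$ for all $t$, then (4.1) holds with $\beta=-c$.*

We need two lemmas. The first shows that, when $v$ is varied, only the normal displacement of the sphere of outgoing velocities contributes at top order.

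**Lemma 4.2.** *Let $g$ be locally Lipschitz. For each $v_*$, for almost all $v$ and all unit vectors $h$,*
$$
\Big|h\cdot\nabla_vDg(v,v_*)+|v-v_*|\,h\cdot\nabla g(v)\Big|\le\int|h\cdot(\sigma+u)|\,|\sigma\cdot\nabla g(v')|\,B(v-v_*,d\sigma)+C\sup_\sigma|g(v')|.
$$

*Proof.* For fixed $v_*$ and $\sigma$, the map $v\mapsto v'$ has Jacobian $2^{-d}(1+u\cdot\sigma)$, so it pulls back null sets to null sets. Hence, for almost all $v$, the function $g$ is differentiable at $v$, and at $v'$ for almost all $\sigma$.

Since $b$ is even, $Dg=\int\{2g(v')-g(v)-g(v_*)\}B(v-v_*,d\sigma)$. The sphere described by $v'$ contains $v$ and $v_*$. So, by (1.1), the variation of the kernel contributes at most $4\kappa\sup_\sigma|g(v')|$ to the derivative.

The derivative of $2v'$ in direction $h$ is
$$
h+(h\cdot u)\sigma=\big(h\cdot(\sigma+u)\big)\sigma+h_T,\qquad h_T=h-(h\cdot\sigma)\sigma.
$$
The first term gives the integral in the statement. With $H(\sigma)=g(v')$, the second contributes $2\int h_T\cdot\nabla_\sigma H\,B(u,d\sigma)$.

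Write $h_T=\sum_i\sigma_iZ_i$, where the vector field $Z_i(\sigma)=\sigma_ih-(h\cdot\sigma)e_i$ generates rotations. Rotating $B(u,\cdot)$ amounts to rotating $u$. So (1.1) gives
$$
\Big|\int Z_i\Phi\,B(u,d\sigma)\Big|\le\kappa\sup|\Phi|
$$
for all Lipschitz $\Phi$. Since $\sigma_iZ_iH=Z_i(\sigma_iH)-HZ_i\sigma_i$, the tangential term is at most $C\sup|H|$. ∎

We will see that $\int|h\cdot(\sigma+u)|B(u,d\sigma)\le1$, with equality for $h=\pm u$. So the integral in Lemma 4.2 just balances the damping term. A strict gain comes from a weight which depends on the direction of differentiation. Set $q(h,v)=1-(h\cdot v)^2/|v|^2$ and
$$
\psi(v,h)=(R_1+|v|)^{k-1}\big(1-\delta q(h,v)\big).
$$
Define
$$
\omega_\rho(v)=\int|v-v_*|\rho(dv_*),\qquad\Gamma_\rho(v,h)=\iint|h\cdot(\sigma+u)|\frac{\psi(v',\sigma)}{\psi(v,h)}B(v-v_*,d\sigma)\rho(dv_*).
$$
For $\rho\in\mathcal P$ we have $|v|-1\le\omega_\rho(v)\le\langle v\rangle$.

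**Lemma 4.3.** *There are constants $\delta\in(0,1/2]$, $R_1\ge1$, $c,\eta_0>0$ and $C_0<\infty$ such that, for all $\rho\in\mathcal P$, all $v\ne0$ and all unit vectors $h$,*
$$
\Gamma_\rho(v,h)\le\omega_\rho(v)-3c\langle v\rangle+C_0.
$$
*If $W_1(\rho,\gamma)\le\eta_0$, the term $C_0$ may be omitted.*

*Proof.* Since $b$ is even,
$$
\int|h\cdot(\sigma+u)|B(u,d\sigma)=\int|h\cdot u|\vee|h\cdot\sigma|\,B(u,d\sigma)\le1-c_1q(h,u),
$$
where $c_1=\frac12\inf_{h,u}\int(1-|h\cdot\sigma|)B(u,d\sigma)>0$. Here we used $1-y\vee z\ge(1-y)(1-z)$ for $y,z\in[0,1]$. Take $\delta\le c_1$ and set $\psi_0(v,h)=1-\delta q(h,v)$. Define
$$
\Psi=\int|h\cdot(\sigma+u)|\psi_0(v',\sigma)B(u,d\sigma),\qquad J=\int|h\cdot(\sigma+u)|q(\sigma,v')B(u,d\sigma).
$$
Then
$$
\psi_0(v,h)-\Psi\ge c_1q(h,u)+\delta J-\delta q(h,v).\tag{4.2}
$$
The function $J$ is continuous in $(v,v_*,h)$ for $v\ne v_*$, and is homogeneous of degree $0$ in $(v,v_*)$. At $v_*=0$ it is positive, because then $q(\sigma,v')=(1-u\cdot\sigma)/2$. By compactness there are $\eta,c_2>0$, independent of $\delta$, such that
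$$
J+q(h,u)-q(h,v)\ge c_2\qquad\text{whenever }|v_*|\le\eta|v|.
$$
So the left side of (4.2) is at least $\delta c_2$ in this region, and at least $-\delta$ elsewhere, where $|v-v_*|\le(1+\eta^{-1})|v_*|$. Hence
$$
G:=\int|v-v_*|(\psi_0(v,h)-\Psi)\rho(dv_*)\ge\delta(c_2\langle v\rangle-C_2),
$$
with $C_2$ independent of $\delta$. In particular, $G\ge\delta c_2\langle v\rangle/2$ for $|v|\ge R_0=2C_2/c_2$.

For $|v|\le R_0$, (4.2) also gives
$$
G\ge c_1\int|v-v_*|q(h,u)\rho(dv_*)-\delta(1+R_0).
$$
The integrand is Lipschitz in $v_*$, uniformly in $v$ and $h$. When $\rho=\gamma$, the integral has a positive lower bound on $\mathbb B_{R_0}\times S^{d-1}$. We can therefore fix $\eta_0$, and then $\delta$, so that $G\ge\delta c_2\langle v\rangle/2$ for all $v$ whenever $W_1(\rho,\gamma)\le\eta_0$.

Finally, $|v'|\le|v|+|v_*|$, so
$$
(R_1+|v'|)^{k-1}\le(R_1+|v|)^{k-1}(1+|v_*|/R_1).
$$
Since $\Psi\le1$ and $\frac12\le\psi_0\le1$, it follows that $\Gamma_\rho\le\omega_\rho-G/\psi_0+2\langle v\rangle/R_1$. Take $R_1$ large. ∎

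*Proof of Proposition 4.1.* Write $f_t=a_t|v|^2+g_t$ and $S_t=\|f_t\|$. Set
$$
Y_t=\operatorname*{ess\,sup}_v\sup_{|h|=1}\frac{|h\cdot\nabla g_t(v)|}{\psi(v,h)}.
$$
If $n<\infty$, take the supremum only over a fixed ball of radius at least $3n$, and restrict $v$ to that ball in what follows. Then $Y_t$ is bounded on $[0,T]$. The constants will not depend on the radius, which is sent to infinity at the end. Without this restriction, $Y_t$ is comparable to $[f_t]$.

For $n<\infty$, we have
$$
\nabla L^n_\rho g(v)=\int\nabla_vDg(v,v_*)\rho^v(dv_*)+\frac1n\nabla\chi(v/n)\int_{\mathbb B_n}\tilde Dg(v,v_*)\rho(dv_*),
$$
where $\rho^v\in\mathcal P$ is the measure $\chi(v/n)1_{\mathbb B_n}\rho$ completed by a mass at $0$. By (2.2), for $g=g_t$ the last term is at most $CY_t\langle v\rangle^{k-1}$. For $n=\infty$ that term is absent and $\rho^v=\rho$. Write $\omega$ and $\Gamma$ for the quantities of Lemma 4.3 formed with $\rho^v_t$. By Lemma 4.2, for almost all $(t,v)$,
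$$
\frac{|h\cdot\nabla L^n_{\rho_t}g_t+\omega\,h\cdot\nabla g_t|}{\psi(v,h)}\le\big(\Gamma+C1_{\{n<\infty\}}\big)Y_t+C\langle v\rangle S_t.\tag{4.3}
$$

The coefficient $a_t$ need not be differentiable, so we replace it by an approximation adapted to $v$. Fix $R\ge1$, and set
$$
r=R\langle v\rangle,\qquad\bar a_t=r^{-2}f_t(re_1).
$$
By the definition of $S_t$ and by (2.3),
$$
|\bar a_t-a_t|\le CS_tr^{k-2},\qquad|\partial_t\bar a_t|\le C(S_tr^{k-1}+Y_tr^{k-2}).
$$
When $n<\infty$, the term in $Y_t$ arises only for $r\le2n$, and involves $g_t$ only on $\mathbb B_{3n}$. Define
$$
p_t=\frac{h\cdot(\nabla f_t(v)-2\bar a_tv)}{\psi(v,h)},
$$
using the version $\nabla f_t=\nabla f_0+\int_0^t\nabla L^n_{\rho_s}f_s\,ds$. For almost all $v$, this is absolutely continuous in $t$. It differs from $h\cdot\nabla g_t/\psi$ by at most $CS_t$. The contribution of $\partial_t\bar a_t$ to $\dot p_t$ is at most
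$$
C(R^{k-1}\langle v\rangle S_t+R^{k-2}Y_t).
$$
Fix $R$ so large that the coefficient of $Y_t$ here is at most $c$. Then (4.3) and Lemma 4.3 give
$$
|\dot p_t+\omega p_t|\le(\omega+\beta-c\langle v\rangle)Y_t+C\langle v\rangle S_t.
$$
Here $\beta$ is a constant, which may be taken to be $-c$ under the additional hypothesis. The coefficient of $Y_t$ is nonnegative, since it dominates $\Gamma$.

Set $Y=\sup_te^{-\beta t}Y_t$, $S=\sup_te^{-\beta t}S_t$ and $\tilde p_t=e^{-\beta t}p_t$. If $cY\le2CS$, there is nothing to prove. Otherwise, since $0\le\omega+\beta\le(1+|\beta|)\langle v\rangle$, there is a constant $\varepsilon>0$ such that
$$
|\partial_t\tilde p_t+(\omega+\beta)\tilde p_t|\le(\omega+\beta)(1-\varepsilon)Y.
$$
Hence $|\tilde p_t|\le|p_0|\vee(1-\varepsilon)Y$. On taking suprema we obtain $Y\le Y_0+(1-\varepsilon)Y+CS$, which gives (4.1). ∎

## 5. Stability of the linearized equation

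In this section $k$ is admissible.

**Proposition 5.1.** *In every environment, equation (2.4) has a solution starting from any $f_0\in X$. Every solution satisfies $[f_{s+t}]\le Ce^{Ct}[f_s]$ for all $s,t\ge0$.*

**Proposition 5.2.** *Suppose that $\inf b>0$. There are constants $T<\infty$ and $\eta>0$ with the following property. Suppose that $\|\rho_t-\gamma\|_{\rm TV,2}\le\eta$ for $t\le T$, and let $f\in\mathcal F_k$. Then there is a linear combination $I$ of $v_1,\dots,v_d,|v|^2$ such that any solution of (2.4) starting from $f-I$ satisfies $[f_T]\le1/2$.*

*Proof of Proposition 5.1.* It suffices to work on $[0,1]$. Let $n\le\infty$, let $(f_t)$ solve the equation with operator $L^n_{\rho_t}$, and set $z_s=(L^n_{\rho_s}-L_0)f_s$. Variation of constants, applied on each ball, gives
$$
f_t=P_tf_0+\int_0^tP_{t-s}z_s\,ds.\tag{5.1}
$$
Suppose that $[f_t]$ is bounded. Then (2.3) and (3.2) give
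$$
\|f_t\|\le C\|f_0\|+C\int_0^t[f_s]\,ds.
$$
Combining this with Proposition 4.1 and Gronwall's lemma, we get $[f_t]\le C[f_0]$, uniformly in $n$. The case $n=\infty$ is the second assertion.

For existence, take $n<\infty$. The operators $L^n_{\rho_t}$ are bounded on the Lipschitz functions on $\mathbb B_R$, uniformly in $t$, for each $R\ge3n$. Picard iteration gives consistent solutions on these balls, and hence a solution $f^n$ on $\mathbb R^d$. The corresponding $z_s$ is bounded and supported in $\mathbb B_{2n}$, so $\|f^n_t\|$ is bounded, by (5.1) and (3.2). Proposition 4.1 now shows that $[f_t^n]$ is bounded. Therefore
$$
[f^n_t]\le C[f_0],\qquad|\partial_tf^n_t|\le C[f_0]\langle v\rangle^{k+1},
$$
uniformly in $n$. These bounds also control the coefficient of $|v|^2$ in $f^n_t$. By the Arzelà–Ascoli theorem, a subsequence converges locally uniformly, and the limit satisfies the same bounds. It solves (2.4), by (2.2) and dominated convergence. ∎

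*Proof of Proposition 5.2.* Take $\eta\le\eta_0$, so that $W_1(\rho_t,\gamma)\le\eta_0$. Work in $L^2(\gamma)$ modulo constants, and write $|f|_\gamma$ for the norm, which is the standard deviation. Let $I$ be the orthogonal projection of $f$ onto the span of $v_1,\dots,v_d,|v|^2$. Set $f_0=f-I$. Then $[f_0]+|f_0|_\gamma\le C$.

The operator $L_\gamma$ is the usual linearized collision operator. It is symmetric, it annihilates this span, and its quadratic form is at most $-\lambda_0|\cdot|^2_\gamma$ on the orthogonal complement, for some $\lambda_0>0$; see [2]. By (2.2) and Proposition 5.1,
$$
|(L_{\rho_t}-L_\gamma)f_t|_\gamma\le C\eta e^{Ct}.
$$
An energy estimate for each of the two orthogonal components of $f_t$ now gives
$$
|f_t|_\gamma\le Ce^{-\lambda_0t}+C\eta e^{Ct}.\tag{5.2}
$$

For all $R$ and $\varepsilon>0$, there is a constant $C_{R,\varepsilon}$ such that every $F=a|v|^2+g\in X$ satisfies
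$$
\sup_{\mathbb B_R}|g|\le\varepsilon[F]+C_{R,\varepsilon}|F|_\gamma.\tag{5.3}
$$
For otherwise there is a sequence with $\sup_{\mathbb B_R}|g_j|=1$, $[F_j]\le1/\varepsilon$ and $|F_j|_\gamma\to0$. Along a subsequence, $g_j\to g$ locally uniformly and in $L^2(\gamma)$, and $a_j\to a$. Then $a|v|^2+g$ is constant, and hence zero. Since $k<2$, this forces $g=0$, a contradiction.

Write $f_t=a_t|v|^2+g_t$. Apply (5.1) on $[t,t+\tau]$, where $\tau\le1$, and split $g_t$ using the cutoff $\chi(v/R)$. By (3.2) and Proposition 5.1,
$$
\|f_{t+\tau}\|\le C\sup_{\mathbb B_{2R}}|g_t|+C(\tau^{-k}R^{-1}+\tau)[f_t].
$$
Given $\varepsilon>0$, choose $\tau$ small, then $R$ large, and then use (5.3). We obtain
$$
\|f_{t+\tau}\|\le\varepsilon[f_t]+C_\varepsilon|f_t|_\gamma.
$$
Insert this into (4.1), with $\beta=-c$, on the interval $[t+1,t+T_1]$. Using Proposition 5.1 again, we find
$$
[f_{t+T_1}]\le C\big(e^{-cT_1}+\varepsilon e^{CT_1}\big)[f_t]+C_\varepsilon\sup_{t\le s\le t+T_1}|f_s|_\gamma.
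$$
Fix $T_1$, and then $\varepsilon$, so that the coefficient of $[f_t]$ is at most $1/2$. Iterating, and using (5.2), gives
$$
[f_{jT_1}]\le C(j+1)\big(\tfrac12\vee e^{-\lambda_0T_1}\big)^j+C_j\eta.
$$
Choose $j$ large, then $\eta$ small, and set $T=jT_1$. ∎

## 6. Martingale estimate for the Kac process

For $\tau\in\mathcal T=\{2^{-n}:n\ge1\}$, set
$$
\xi(\tau)=\sup_{\tau\le s\le2\tau}\big(\|M_s-M_\tau\|_{(k)}+\tau\|M_s-M_\tau\|_{(k+1)}\big).
$$

**Proposition 6.1.** *Let $0<\alpha\le1/d$ and $\alpha<1-k/2$. There is a constant $C(B,k,\alpha)$ such that every Kac process satisfies*
$$
\sum_{\tau\in\mathcal T}\mathbb E\,\xi(\tau)\le CN^{-\alpha}.
$$

*Proof.* Set $E_0=(-1,1]^d$ and $E_j=2^jE_0\setminus2^{j-1}E_0$ for $j\ge1$. For $\ell\ge0$, let $\mathcal C_{j\ell}$ be the partition of $E_j$ into dyadic cubes of side $2^{j-1-\ell}$. It has at most $C2^{d\ell}$ elements.

Expand $f\in\mathcal F_p$ on $E_j$ as the telescoping series of its averages over these partitions. The coefficients at level $\ell$ are at most $C2^{jp-\ell}$. So, for any finite signed measure $\zeta$ of bounded support,
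$$
\|\zeta\|_{(p)}\le C\sum_{j\ge0}2^{jp}\sum_{\ell\ge0}2^{-\ell}\sum_{A\in\mathcal C_{j\ell}}|\zeta(A)|.\tag{6.1}
$$

Define
$$
\pi_s=\frac12\iiint(\delta_{v'}+\delta_{v'_*}+\delta_v+\delta_{v_*})B(v-v_*,d\sigma)\mu_s^N(dv)\mu_s^N(dv_*).
$$
Then $\pi_s(E_j)\le C(p)2^{-jp}\int\langle v\rangle^{p+1}\mu^N_s(dv)$. Use this with $p=1$, and with $p=4$ together with (1.3). For $s\le1$ we obtain
$$
\mathbb E\,\pi_s(E_j)\le C2^{-j}(1+2^js)^{-3}.
$$
Hence, writing $y=2^j\tau$,
$$
m_j:=\mathbb E\int_\tau^{2\tau}\pi_s(E_j)\,ds\le C2^{-2j}y(1+y)^{-3}.\tag{6.2}
$$

Set $M^*(A)=\sup_{\tau\le s\le2\tau}|M_s(A)-M_\tau(A)|$. Bounding the jumps and the compensator separately gives
$$
\mathbb E M^*(A)\le2\,\mathbb E\int_\tau^{2\tau}\pi_s(A)\,ds,
$$
while Doob's inequality gives
$$
\mathbb E\big(M^*(A)^2\big)\le\frac{16}N\,\mathbb E\int_\tau^{2\tau}\pi_s(A)\,ds.
$$
By Cauchy–Schwarz,
$$
\sum_{A\in\mathcal C_{j\ell}}\mathbb EM^*(A)\le C\big(m_j\wedge(2^{d\ell}m_j/N)^{1/2}\big).
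$$
Multiply by $2^{-\ell}$ and sum over $\ell$, splitting the sum where $2^{d\ell}=Nm_j$. Since $d\ge3$, the result is at most
$$
C\big(m_j\wedge m_j^{1-1/d}N^{-1/d}\big)\le Cm_j^{1-\alpha}N^{-\alpha}.
$$
So, by (6.1) and (6.2),
$$
\mathbb E\,\xi(\tau)\le CN^{-\alpha}\sum_{j\ge0}2^{j(k-2+2\alpha)}\,y^{1-\alpha}(1+y)^{3\alpha-2}.
$$
Since $\alpha<1/2$, the sum of $y^{1-\alpha}(1+y)^{3\alpha-2}$ over all dyadic $y$ is finite. Sum first over $\tau$ and then over $j$, using $k-2+2\alpha<0$. ∎

## 7. Proof of Theorems 1.1, 1.2 and 1.3

Let $k$ be admissible and let $\alpha$ be as in Proposition 6.1. By Proposition 3.1, we may take any $k$ close to $2$ for a general kernel. For hard spheres we may take $k=1$ and $\alpha=1/3$. It therefore suffices to prove the conclusions of Theorem 1.3 for such $k$ and $\alpha$.

**Bounded time intervals.** Use the notation of Lemma 2.1. Fix $t\in(0,1]$ and $f\in\mathcal F_k$. By Proposition 5.1, there is a backward solution with $f_t=f$ and $[f_s]\le C$. By (2.3), $L_{\rho_s}f_s$ lies in $C\mathcal F_{k+1}$.

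Apply Lemma 2.1 on $[\tau,2\tau\wedge t]$ for each $\tau\in\mathcal T$ with $\tau<t$. Since $M$ annihilates $|v|^2$, the right side is at most $C\xi(\tau)$. Sum over $\tau$, and use (2.1) together with the continuity of $\mu_s$ and $\nu_s$ at $s=0$. Taking suprema over $f$ and $t$ gives
$$
\sup_{t\le1}W^{(k)}(\nu_t,\mu_t)\le CW^{(k)}(\nu_0,\mu_0)+C\sum_{\tau\in\mathcal T}\xi(\tau).
$$
For $T=1$, this is (1.4) when $M=0$, and it gives (1.5) by Proposition 6.1. The constants do not depend on the initial states. So the case of general $T$ follows by iteration and the Markov property.

**Contraction.** Suppose now that $b$ is bounded and bounded away from $0$. Lu and Mouhot [10] proved, for $d\ge3$ and such $b$, that
$$
\sup_{\mu\in\mathcal S}\|\phi_t\mu-\gamma\|_{\rm TV,2}\le Ce^{-ct}.
$$
So there is a time $T_0$, independent of $\mu$ and $\nu$, after which $\rho_s=(\phi_s\mu+\phi_s\nu)/2$ satisfies the hypothesis of Proposition 5.2. Differences of elements of $\mathcal S$ annihilate $I$. Hence Lemma 2.1 and (2.1) give
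$$
W^{(k)}(\phi_{t+T}\mu,\phi_{t+T}\nu)\le\tfrac12W^{(k)}(\phi_t\mu,\phi_t\nu),\qquad t\ge T_0.
$$
Together with (1.4), this shows that
$$
W^{(k)}(\phi_t\mu,\phi_t\nu)\le Ce^{-\lambda t}W^{(k)}(\mu,\nu),\qquad t\ge0.\tag{7.1}
$$

**Uniformity in time.** For $n\in\mathbb N$, pass from $\phi_n\mu$ to $\mu^N_n$ through the measures $\phi_{n-j}\mu^N_j$, for $0\le j\le n$. By (7.1),
$$
W^{(k)}(\mu^N_n,\phi_n\mu)\le Ce^{-\lambda n}W^{(k)}(\mu^N_0,\mu)+C\sum_{j=1}^ne^{-\lambda(n-j)}W^{(k)}(\mu^N_j,\phi_1\mu^N_{j-1}).
$$
By (1.5) and the Markov property, each distance in the sum has expectation at most $CN^{-\alpha}$. Finally, take $n=\lfloor t\rfloor$ and apply (1.5) on $[n,n+2]$, conditionally on $\mu_n^N$. This gives
$$
\mathbb E\sup_{t\le s\le t+1}W^{(k)}(\mu^N_s,\phi_s\mu)\le C\big(e^{-\lambda t}W^{(k)}(\mu^N_0,\mu)+N^{-\alpha}\big),
$$
which completes the proof of all three theorems. ∎

## 8. Propagation of chaos

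Kac's notion of chaos asks only for weak convergence of the initial empirical distributions. Part of the energy may then escape to infinity, and the limit is known only to lie in
$$
\bar{\mathcal S}=\{\mu\in\mathcal P:\langle v,\mu\rangle=0\}.
$$
Since our constants are uniform on $\mathcal S$, they cover this situation too.

**Corollary 8.1.** *For hard spheres, $\phi_t$ extends continuously to $\bar{\mathcal S}$, and Theorems 1.1 and 1.2 hold for all $\mu,\nu\in\bar{\mathcal S}$. The path $(\phi_t\mu)_{t\ge0}$ solves (1.2) and lies in $\mathcal S$ for $t>0$. If the initial states $\mu_0^N\in\mathcal S_N$ are random and converge weakly in probability to $\mu$, then*
$$
\sup_{t\ge0}\mathbb E\,W_1(\mu^N_t,\phi_t\mu)\to0.
$$

*Proof.* The set $\bar{\mathcal S}$ is weakly compact, and $W_1$ metrizes its weak topology. The subset $\mathcal S$ is dense, since any missing energy can be supplied by two small atoms at $\pm Re_1$ with $R$ large. So Theorem 1.2 gives the extension, and both estimates pass to the limit.

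By (1.3) with $p=3$, no energy is lost in the limit at positive times. For bounded continuous $f$, the function $Df$ is continuous and of linear growth, so (1.2) also passes to the limit. For the last assertion, condition on $\mu^N_0$ and use bounded convergence. ∎

Chaos of a symmetric sequence of laws is equivalent to convergence of its empirical distributions [16]. So every chaotic sequence of hard-sphere states of zero momentum and unit energy remains chaotic, uniformly in time. When $\langle|v|^2,\mu\rangle<1$, the limit is a solution whose energy jumps at time $0$, of the kind constructed by Lu and Wennberg [11].

We close with a comparison to earlier work. Sznitman [15] proved convergence of the hard-sphere process under a third moment assumption. Mischler and Mouhot [12] obtained estimates uniform in time, with a logarithmic rate, for strongly localized data. Norris [14] obtained the rate $N^{-1/d}$ in $W$ on bounded time intervals for $p>8$, and an algebraic rate for $p>2$. Heydecker [7] obtained $N^{\varepsilon-1/d}$ uniformly in time under high moment bounds, and an algebraic rate for $p>2$. Basile, Benedetto and Orrieri [3] recently proved propagation of entropic chaos for entropically chaotic data. We know of no earlier algebraic rate under the energy bound alone.

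For the Boltzmann equation, Tanaka [17] showed that the flow for Maxwell molecules does not increase the Wasserstein-2 distance. For hard spheres, uniqueness at finite energy is due to Mischler and Wennberg [13] for densities, and to Lu and Mouhot [9] for measures. The stability estimate in [9] has a modulus which depends on the tail of the initial datum. Fournier and Mouhot [6] proved a log-Lipschitz differential inequality in $W_1$ under exponential moment bounds. Heydecker [7] proved Lipschitz estimates in $W$ with exponentially growing constants, and time-uniform Hölder estimates, on sets of bounded higher moments.

Several of our tools are borrowed. The comparison of two evolutions through the linearized equation in their average is taken from [14]. The dyadic decomposition in Section 6 follows [5] and [14]. The gas at rest in Section 3 is a self-similar fragmentation, and the measure $x^2\theta(dx)$ describes its tagged fragment; see [4]. The iteration in Proposition 5.2 uses a two-norm inequality of Doeblin–Fortet type. We have not treated $d=2$, and we have not identified the best $\lambda$, or the best $k$ for a general kernel.
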